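# Universal optimality of parallel lines and sharp constants for integration along curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Design curves of optimal length show that the average along a closed curve of length $L$ can integrate functions of Sobolev smoothness $s$ on a closed surface with an error of order $L^{-s}$. We determine the optimal constant and the local shape of the optimal curves. On every closed, connected surface of area $A$, and for every $s>1/2$, the least worst-case error is asymptotic to $\sqrt{2\zeta(2s)}\,(A/2\pi L)^s$. One family of simple, smooth curves attains it for all $s$, and every asymptotically optimal family converges locally to equally spaced parallel lines. The reason is that parallel lines are universally optimal among planar curves, in the sense of Cohn and Kumar.

The method also solves the corresponding problem for sets of half volume and prescribed perimeter in flat tori of dimension two and three. In particular, lamellae are the ground states of the sharp-interface Ohta–Kawasaki energy at equal volume fractions.

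## 1. Introduction

A spherical $t$-design replaces the integral of a polynomial of degree at most $t$ by an average over finitely many points [11]. Bondarenko, Radchenko, and Viazovska [3] proved that $O(t^d)$ points suffice on $\mathbb S^d$. Ehler and Gröchenig [15] introduced design curves, for which the average is taken along a closed curve. Ehler [12] has now shown that length $O(t^{d-1})$ suffices on every closed, connected Riemannian manifold of dimension $d\ge2$.

These theorems settle orders of magnitude. They leave open how accurate the best curve of a given length is, and what it looks like. For points, such questions are crystallization problems. Their strongest form is the universal optimality of Cohn and Kumar [7], which holds, for instance, for the $E_8$ and Leech lattices [8]. We answer both questions for curves on surfaces.

### 1.1. Curves on the sphere

Let $\mathcal M$ be a closed, connected Riemannian manifold with normalized measure $\mu$. Let $\varphi_0=1,\varphi_1,\dots$ be a real orthonormal eigenbasis of $L^2(\mu)$, with $\Delta\varphi_j=\lambda_j^2\varphi_j$. Curves are closed, rectifiable, and parametrized by arclength. They may intersect or retrace themselves.

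For a curve $\gamma$ of length $L$, put $\hat\gamma_j=\frac1L\int_\gamma\varphi_j$. Thus $\gamma$ is a $t$-design curve if $\hat\gamma_j=0$ whenever $0<\lambda_j\le t$. Its *worst-case error* of order $s$ is
$$
e_s(\gamma):=\sup_{\|\Delta^{s/2}f\|_{L^2(\mu)}\le1}\Big|\frac1L\int_\gamma f-\int_{\mathcal M}f\,d\mu\Big|
=\Big(\sum_{j\ge1}\lambda_j^{-2s}\hat\gamma_j^2\Big)^{1/2},
$$
where $f$ is smooth. For $s>d/2$, every $t$-design curve satisfies $e_s(\gamma)=O(t^{-s})$ by [4], so the curves of [12] have error $O(L^{-s/(d-1)})$. Ehler, Gräf, Neumayer, and Steidl [14] had identified this as the optimal rate when variable speed is allowed. To our knowledge, the optimal constant was not known in any case.

**Theorem 1.1.** *Let $\gamma$ range over the curves of length $L$ on $\mathbb S^2$. For every $s>1/2$,*
$$
\lim_{L\to\infty}L^s\inf_\gamma e_s(\gamma)=2^s\sqrt{2\zeta(2s)}.
$$
*Moreover, the largest mean Euclidean distance satisfies*
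$$
\sup_\gamma\frac1{L^2}\int_\gamma\int_\gamma|x-z|=\frac43-\frac{8\zeta(3)+o(1)}{L^3}.
$$

By Stolarsky's invariance principle [24], the second formula also determines the asymptotics of the least $L^2$ cap discrepancy of a curve.

### 1.2. Curves on closed surfaces

The constant depends on the surface only through its area.

**Theorem 1.2.** *Let $\mathcal M$ be a closed, connected surface of area $A$, and let $\gamma$ range over the curves of length $L$. For every $s>1/2$,*
$$
\lim_{L\to\infty}L^s\inf_\gamma e_s(\gamma)=c_s:=\sqrt{2\zeta(2s)}\,\Big(\frac A{2\pi}\Big)^s .
$$
*There are simple, smooth curves $\gamma_L$ of length $L$ such that $L^se_s(\gamma_L)\to c_s$ for all $s>1/2$ simultaneously.*

We call the arclength measure on a family of parallel lines in $\mathbb R^2$ with spacing one a *grating*. The next theorem says that optimal curves form stripes.

**Theorem 1.3.** *Suppose that curves $\gamma_L$ of length $L\to\infty$ satisfy $L^se_s(\gamma_L)\to c_s$ for one $s>1/2$. Choose a point of $\mathcal M$ and an orthonormal frame uniformly at random, and view $\gamma_L$ in the corresponding normal coordinates, magnified by $L/A$. Then its arclength measure converges in distribution, in the vague topology, to a grating with uniformly distributed direction and offset.*

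On flat tori no limit is needed.

**Theorem 1.4.** *Let $\gamma$ be a noncontractible curve of length $L$ on a flat two-dimensional torus of area $A$, and let $F$ be completely monotone on $(0,\infty)$. Then*
$$
\sum_{j\ge1}F(\lambda_j^2)\,\hat\gamma_j^2\ \ge\ 2\sum_{n\ge1}F\big((2\pi nL/A)^2\big).
$$
*Every simple closed geodesic attains equality. If the right-hand side is finite and nonzero, no other curve does.*

The closest earlier results concern exact designs. King and Mixon [18] give spectral lower bounds on the length of spherical design curves, and Ehler [13] shows that Korobov curves are shortest design curves on the torus. Parallel lines are also known to be asymptotically optimal for the planar average-distance problem [20].

We do not determine the best constant in the theorem of [12] on exact design curves. Our sharp results for curves are also restricted to dimension two.

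### 1.3. Sets of prescribed perimeter

Averages over sets are treated alongside curves in [12, Section 6]. For a set $E$, define $e_s(E)$ as above, with the average over $E$ in place of the average along $\gamma$. Perimeter now plays the role of length. A set is *lamellar of width $a$* if it and its complement consist of alternating parallel slabs of width $a$.

**Theorem 1.5.** *Let $\mathbb T$ be a flat torus of dimension two or three. Let $E\subseteq\mathbb T$ have finite perimeter and volume $|\mathbb T|/2$, and put $a=|\mathbb T|/\operatorname{Per}(E)$. For $0<s\le1$,*
$$
e_s(E)^2\ \ge\ \frac8{\pi^2}\Big(\frac a\pi\Big)^{2s}\sum_{n\ge0}(2n+1)^{-2-2s}.
$$
*In particular, $e_1(E)^2\ge a^2/12$. Equality holds if and only if $E$ is lamellar of width $a$, up to a null set.*

The case $s=1$ concerns the sharp-interface Ohta–Kawasaki energy [22],
$$
\mathcal E_\alpha(E)=\operatorname{Per}(E)+\alpha\int_{\mathbb T}|\nabla v|^2,\qquad \Delta v=1_E-1_{\mathbb T\setminus E}.
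$$
Its minimizers at equal volume fractions have long been expected to be lamellar. This is known in dimension one [21], for small $\alpha$ [1, 23], and in thin domains [19]. For large $\alpha$, the energy of minimizers is uniformly distributed [2]. Daneri and Runa [10] obtain stripes for isotropic kernels with fast decay near a critical parameter. We are not aware of an earlier proof of the following.

**Corollary 1.6.** *Let $\mathbb T=\mathbb R^d/\Lambda$ with $d\in\{2,3\}$, let $\alpha>0$, and put $a_*=(6/\alpha)^{1/3}$. Every set of half volume satisfies*
$$
\mathcal E_\alpha(E)\ge\frac{3|\mathbb T|}{2a_*}.
$$
*If the dual lattice of $\Lambda$ contains a vector of length $1/(2a_*)$, the minimizers are exactly the lamellar sets of width $a_*$. For every $\Lambda$, lamellar sets attain the bound up to a factor $1+o(1)$ as $\alpha\to\infty$.*

### 1.4. Method

The lower bounds are linear programming bounds in the spirit of Yudin [25] and of Cohn and Kumar [7]. They rest on three ingredients:

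- (a) A long curve through $x$ crosses every small circle around $x$ at least twice, and a straight line does so with the least length.
- (b) By Archimedes' hat-box theorem, every even, unimodal density on the line is the projection of a nonnegative radial density in the plane.
- (c) The Hermite interpolant of a Gaussian at the nonzero integers is a positive combination of Fourier transforms of unimodal densities on $[-1,1]$.

The support condition in (c) is decisive. A kernel supported in the unit disc sees only one line of a grating, so (a) is sharp. Interpolants of this kind are familiar from the Beurling–Selberg problem [5], and the expansion in partial products follows an idea of [7]. The new points are the unimodality of these products and its combination with (a) and (b). We implement (c) by a chain of linear differential equations.

For the upper bound, we fill small triangles with parallel segments and correct the low frequencies by adjusting local lengths. The idea of adjusting local lengths comes from [12].

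### 1.5. Outline

Section 2 proves universal optimality in the plane, and Section 3 applies it to the torus. Section 4 constructs the curves on a surface. Section 5 proves Theorems 1.1–1.3, and Section 6 treats sets. Appendix A contains the passage from graphs to simple curves.

## 2. Universal optimality in the plane

We use $\hat f(\xi)=\int f(x)e^{-2\pi i\xi\cdot x}dx$. Let $G_\tau$ be the Gaussian on $\mathbb R^2$ with $\hat G_\tau(\xi)=e^{-\tau|\xi|^2}$.

### 2.1. The abstract principle

**Definition 2.1.** A locally finite measure $\sigma$ on $\mathbb R^2$ is a *curve system* if, for every $x\in\operatorname{supp}\sigma$, there is a $1$-Lipschitz map $c:\mathbb R\to\mathbb R^2$ with $c(0)=x$ and $c_*(dy)\le\sigma$. Here $c_*(dy)$ is the image of Lebesgue measure.

A random measure is *stationary* if its law is translation invariant. It has *intensity one* if its expectation is Lebesgue measure.

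**Theorem 2.2.** *Let $\sigma$ be a stationary random curve system of intensity one with $\mathbb E\,\sigma([0,1]^2)^2<\infty$. Then, for every $\tau>0$,*
$$
\mathbb E\,\big(G_{\tau/2}*\sigma(0)\big)^2\ \ge\ \vartheta(\tau):=\sum_{n\in\mathbb Z}e^{-\tau n^2}.
$$
*If equality holds for some $\tau$, then $\sigma$ is almost surely a grating.*

### 2.2. Proof of the principle

**Lemma 2.3** (Radial lifts). *Let $d\in\{2,3\}$. Let $g\ge0$ be an even, bounded, compactly supported function on $\mathbb R$ that is nonincreasing on $[0,\infty)$. Then there is a positive, rotation invariant measure $g^\sharp$ on $\mathbb R^d$ whose projection onto every line through the origin has density $g$. Its Fourier transform is $\hat g(|\xi|)$.*

*Proof.* Let $\omega_R$ be the uniform probability measure on the sphere of radius $R$ in $\mathbb R^3$, projected to $\mathbb R^d$. Its projection onto a line is uniform on $[-R,R]$. Take
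$$
g^\sharp=\int_0^\infty2R\,\omega_R\,d(-g)(R).\qquad\square
$$

For $d=2$, the measure $\omega_R$ has density $(2\pi R)^{-1}(R^2-|x|^2)^{-1/2}$ on $|x|<R$.

Let $u_m=\lceil m/2\rceil^2$, so that $(u_m)_{m\ge1}=(1,1,4,4,9,9,\dots)$. For $\xi\in\mathbb R$ and $m\ge0$, define
$$
P_m(\xi)=\prod_{i>m}\Big(1-\frac{\xi^2}{u_i}\Big).
$$
Then $P_0(\xi)=(\sin\pi\xi/\pi\xi)^2\ge0$ and $P_m(\xi)=O(|\xi|^{-2-2m})$. Moreover, $P_m\to1$ pointwise.

**Lemma 2.4** (Positive kernels). *For $m\ge1$, the function $P_m(|\xi|)$ on $\mathbb R^2$ is the Fourier transform of a continuous, radial probability density $K_m$. This density is positive for $|x|<1$ and zero otherwise. In particular, $|P_m|\le1$. Furthermore,*
$$
\int_{\mathbb R}K_m(y,0)\,dy=\sum_{n\in\mathbb Z}P_m(n).\tag{2.1}
$$

*Proof.* For $j\ge0$, let $q_j$ be the probability density proportional to $\cos^{2j}(\pi y)$ on $[-\frac12,\frac12]$. For $j\ge1$, differentiation shows that $q_j''+4\pi^2j^2q_j$ is a multiple of $q_{j-1}$. There are no boundary terms, because $q_j\in C^1(\mathbb R)$. Hence $(1-\xi^2/j^2)\hat q_j=\hat q_{j-1}$. Since $\hat q_0=\sin\pi\xi/\pi\xi$, we obtain
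$$
\hat q_j(\xi)=\prod_{n>j}(1-\xi^2/n^2),\qquad P_m=\hat q_{\lfloor m/2\rfloor}\,\hat q_{\lceil m/2\rceil}.
$$

Lemma 2.3 applies to each $q_j$. It gives $q_0^\sharp=\omega_{1/2}$ and
$$
q_j^\sharp(x)=\frac1\pi\int_{|x|}^{1/2}\frac{-q_j'(R)}{\sqrt{R^2-|x|^2}}\,dR,\qquad j\ge1,\quad |x|<\tfrac12.
$$
These densities are positive on the open disc of radius $1/2$ and vanish outside it. For $j\ge1$ they are bounded, since $|q_j'(R)|\le C_jR$. Therefore
$$
K_m=q^\sharp_{\lfloor m/2\rfloor}*q^\sharp_{\lceil m/2\rceil}
$$
has the stated properties.

The function $z\mapsto\int K_m(y,z)\,dy$ is continuous, vanishes for $|z|\ge1$, and has Fourier transform $P_m$. Poisson summation gives (2.1). $\square$

**Lemma 2.5** (Crossing circles). *Let $\sigma$ be a curve system and $m\ge1$. Then*
$$
K_m*\sigma(x)\ge\int_{\mathbb R}K_m(y,0)\,dy,\qquad x\in\operatorname{supp}\sigma .
$$
*If equality holds on all of $\operatorname{supp}\sigma$, then $\sigma$ is the arclength measure on a family of parallel lines with mutual distances at least one.*

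*Proof.* Write $K_m(x)=K(|x|)$. Take $c$ from Definition 2.1 and put $\varrho(y)=|c(y)-x|$. This function is $1$-Lipschitz and vanishes at $0$. It is unbounded on both half-lines, because $\sigma$ is locally finite. Thus
$$
K_m*\sigma(x)\ge\int_{\mathbb R}K(\varrho)\,dy\ge\int_{\mathbb R}K(\varrho)\,|\varrho'|\,dy\ge2\int_0^1K(r)\,dr .
$$

Suppose that equality holds. Since $K>0$ on $[0,1)$, we have $\sigma=c_*(dy)$ on the open unit disc around $x$, and $\varrho(y)=|y|$ for $|y|\le1$. Apply this at every point $c(y_0)$, with the shifted map $c(y_0+\cdot)$. It follows that $c$ is locally an isometry, hence a straight line with unit speed. It also follows that $\sigma$ has no other mass at distance less than one from this line. $\square$

*Proof of Theorem 2.2.* Let $S$ be the spectral measure of $\sigma$, including the contribution of the mean; see [9, Chapter 8]. It is positive and translation bounded, and
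$$
\mathbb E\,(G_{\tau/2}*\sigma(0))^2=\int e^{-\tau|\xi|^2}dS(\xi),\qquad
\mathbb E\int_{[0,1]^2}K*\sigma\,d\sigma=\int\hat K\,dS
$$
for even $K\in C_c^\infty(\mathbb R^2)$. The second identity extends to $K=K_m$ by mollification, since $P_m=O(|\xi|^{-4})$ for $m\ge1$. Jensen's inequality and the limit $\tau\to\infty$ in the first identity give $S(\{0\})\ge1$.

Define
$$
\delta_m(\tau)=\int P_m(|\xi|)\,e^{-\tau|\xi|^2}dS(\xi)-\sum_{n\in\mathbb Z}P_m(n)\,e^{-\tau n^2}.
$$
By dominated convergence, $\delta_m(\tau)$ tends, as $m\to\infty$, to the difference $\delta_\infty(\tau)$ of the two sides in the theorem. We use three facts.

1. Since $P_0\ge0$ vanishes at the nonzero integers, $\delta_0(\tau)\ge S(\{0\})-1\ge0$ for $\tau>0$.
2. For $m\ge1$, the function $\delta_m$ is continuous on $[0,\infty)$. By (2.1), intensity one, and Lemma 2.5,
$$
\delta_m(0)=\mathbb E\int_{[0,1]^2}\Big(K_m*\sigma-\int_{\mathbb R} K_m(y,0)\,dy\Big)d\sigma\ \ge0.\tag{2.2}
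$$
3. The identity $-\xi^2P_m=u_m(P_{m-1}-P_m)$ gives $\delta_m'=u_m(\delta_{m-1}-\delta_m)$.

Integrating the third fact yields
$$
\delta_m(\tau)=e^{-u_m\tau}\delta_m(0)+\int_0^\tau u_me^{-u_mv}\,\delta_{m-1}(\tau-v)\,dv .\tag{2.3}
$$
By induction, $\delta_m\ge0$ for all $m$. Hence $\delta_\infty\ge0$.

For the equality case, let $T$ be the sum of independent exponential variables with rates $u_2,u_3,\dots$. Since $\sum1/u_m<\infty$, we have $\mathbb P(T<\tau)>0$ for every $\tau>0$. Iterating (2.3), starting from $\delta_1(v)\ge e^{-v}\delta_1(0)$, gives
$$
\delta_\infty(\tau)\ge e^{-\tau}\,\mathbb P(T<\tau)\,\delta_1(0).
$$
So $\delta_\infty(\tau)=0$ forces $\delta_1(0)=0$. By (2.2) and the continuity of $K_1*\sigma$, equality in Lemma 2.5 then holds almost surely on all of $\operatorname{supp}\sigma$.

Thus $\sigma$ consists of parallel lines at distances at least one. The convolution $\omega_{1/2}*\sigma$ is the indicator function of the strips of width one around these lines. Its expectation is one, so the strips almost surely cover the plane up to a null set. All gaps are therefore equal to one. $\square$

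## 3. The torus: a model case

*Proof of Theorem 1.4.* Rescale the torus $\mathbb R^2/\Lambda$ so that $A=L$. This preserves complete monotonicity of $F$. Let $\sigma$ be the periodic lift of the arclength measure of $\gamma$, translated by a uniformly distributed element of the torus. It is stationary and has intensity one.

Every lift $c:\mathbb R\to\mathbb R^2$ of $\gamma$ satisfies $c(y+L)=c(y)+v$ with $0\ne v\in\Lambda$. Hence $c_*(dy)$ is a sum of distinct lattice translates of one period, and $\sigma$ is a curve system. By Parseval's identity, Theorem 2.2 reads
$$
\sum_{j\ge1}e^{-\tau(\lambda_j/2\pi)^2}\hat\gamma_j^2\ \ge\ 2\sum_{n\ge1}e^{-\tau n^2}.
$$
By Bernstein's theorem, $F$ is a positive mixture of exponentials, and the inequality follows.

A simple closed geodesic lifts to a grating, for which Poisson summation gives equality. Conversely, equality with a finite, nonzero value implies equality for some $\tau>0$. Then $\sigma$ is a grating, so $\gamma$ is a closed geodesic traversed once. $\square$

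## 4. Curves on surfaces with adjusted local length

Let $\mathcal M$ be a closed, connected surface with area measure $dx$ and area $A$. Put $h=A/L$.

Let $H_\tau(x,z)$ be the heat kernel with respect to $dx$ at time $\tau h^2/4\pi^2$. We use the standard short-time estimates; see [6]. For fixed $\tau$ and $h\to0$,
$$
h^2H_\tau(x,\exp_x hy)\to G_\tau(y),\tag{4.1}
$$
uniformly in $x$ and locally uniformly in $y$. For $\tau h^2\le1$,
$$
h^2H_\tau(x,z)\le C\tau^{-1}e^{-c\,d(x,z)^2/(\tau h^2)}.\tag{4.2}
$$

For a measure $\nu$ of mass $A$, write $H_\tau\nu=\int H_\tau(\cdot,z)\,d\nu(z)$ and define
$$
D_\nu(\tau)=\frac1A\int H_\tau\nu\,d\nu-1=\int(H_{\tau/2}\nu)^2d\mu-1 .
$$
If $\nu$ is $h$ times the arclength measure of a curve $\gamma$ of length $L$, we write $D_\gamma$. Then
$$
D_\gamma(\tau)=\sum_{j\ge1}e^{-\tau(h\lambda_j/2\pi)^2}\hat\gamma_j^2 ,
$$
and therefore
$$
\Big(\frac{2\pi}h\Big)^{2s}e_s(\gamma)^2=\int_0^\infty\frac{\tau^{s-1}}{\Gamma(s)}D_\gamma(\tau)\,d\tau,\qquad
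2\zeta(2s)=\int_0^\infty\frac{\tau^{s-1}}{\Gamma(s)}\big(\vartheta(\tau)-1\big)\,d\tau .\tag{4.3}
$$
Since $D_\gamma$ is decreasing, it follows that
$$
D_\gamma(\tau)\le C_s\,\tau^{-s}h^{-2s}e_s(\gamma)^2.\tag{4.4}
$$

**Proposition 4.1.** *Fix an integer $k\ge2$. For all large $L$, there is a simple, smooth curve $\gamma_L$ of length $L$ such that:*

1. *its length in any ball of radius $\varrho$ is at most $C\varrho\max(1,\varrho/h)$;*
2. $e_k(\gamma_L)\le Ch^k$;
3. *$D_{\gamma_L}(\tau)\to\vartheta(\tau)-1$ for every $\tau>0$.*

The proof occupies the rest of this section. Constants depend only on $\mathcal M$ and $k$. Set
$$
r=\log(1/h),\qquad R=rh,\qquad b=(1+r^{-1/2})\,h .
$$

### 4.1. An initial graph

Fix a smooth triangulation of $\mathcal M$, and subdivide each parameter triangle into $\lceil h^{-1/2}\rceil^2$ congruent triangles. For each small triangle $T$, make an affine change of coordinates so that the metric is Euclidean at one point of $T$.

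The resulting charts $(y_1,y_2)$ extend to neighborhoods of fixed size and have uniformly bounded derivatives of every order. In its chart, $T$ is a triangle with diameter of order $\sqrt h$ and angles bounded below. Within distance $\sqrt h$ of $T$, the metric is Euclidean up to $O(\sqrt h)$.

Let $\mathcal G$ be the union, counted with multiplicity, of all closed polygons
$$
\partial T\qquad\text{and}\qquad\partial\big(T\cap\{2nb\le y_2\le(2n+1)b\}\big),\quad n\in\mathbb Z,
$$
where we keep only the intersections with nonempty interior. This is a connected graph whose degrees are even and bounded. Inside $T$, it consists of the chords $y_2\in b\mathbb Z$, each covered once. The edges of the triangles are covered at most four times.

Let $\nu_0$ be $b$ times the arclength measure of $\mathcal G$. Every ball $B_\varrho$ satisfies
$$
\nu_0(B_\varrho)\le C\varrho\max(h,\varrho).\tag{4.5}
$$

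### 4.2. Local weights

Choose a maximal $R$-separated set $\{x_i\}$. Let $\chi_i\ge0$ be a smooth partition of unity with
$$
\operatorname{supp}\chi_i\subseteq B_{2R}(x_i),\qquad\chi_i\ge c\ \text{ on }B_R(x_i),\qquad|\partial^\beta\chi_i|\le C_\beta R^{-|\beta|}.
$$
Near $x_i$, use the chart of a small triangle containing $x_i$. Let $U_i$ be the coordinate disc of radius $3R$ around $x_i$. These discs have bounded overlap.

Call $i$ *interior* if $U_i$ lies in the interior of that triangle. The edges of the small triangles have total length $O(h^{-1/2})$. Hence the discs with noninterior index have total area $O(r\sqrt h)$.

Let $\psi\in C_c^\infty(U_i)$. Each $U_i$ meets boundedly many triangles. In each of them, the chords form a Riemann sum in $y_2$. The edges carry $\nu_0$-mass $O(hR)$ in $U_i$. Since $\sqrt h\le1/r$, we obtain
$$
\Big|\int\psi\,d\nu_0-\int\psi\,dx\Big|\le\frac{CR^2}{r}\big(\|\psi\|_\infty+R\|\nabla\psi\|_\infty\big).\tag{4.6}
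$$
For interior $i$, the Euler–Maclaurin formula gives
$$
\Big|\int\psi\,d\nu_0-\int\psi\,dx\Big|\le Ch^k\|\partial_2^k\psi\|_{L^1}+C\sqrt h\,R^2\|\psi\|_\infty .\tag{4.7}
$$
The last term accounts for the distortion of the metric.

Equip the polynomials of degree less than $k$ with the supremum norm on $U_i$. By (4.6), the bilinear form $R^{-2}\int\chi_i\,p\,\tilde p\,d\nu_0$ is uniformly positive definite for small $h$. So there is a unique polynomial $p_i$ of degree less than $k$ such that the signed measure
$$
\eta_i=\chi_i(1+p_i)\,\nu_0-\chi_i\,dx
$$
annihilates all polynomials of degree less than $k$. By (4.6) and (4.7),
$$
\|p_i\|_\infty\le C/r\ \text{ for all }i,\qquad\|p_i\|_\infty\le Cr^{-k}\ \text{ for interior }i.\tag{4.8}
$$

Put $w=1+\sum_i\chi_ip_i$ and $\nu=w\nu_0$. Then $w=1+O(1/r)$ and $\nu-dx=\sum_i\eta_i$. In particular, $\nu$ has mass $A$.

**Lemma 4.2.** *For every smooth $f$,*
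$$
\Big|\int f\,d\nu-\int f\,dx\Big|\le Ch^k\|f\|_{H^k(\mathcal M)}.
$$
*Moreover, $D_\nu(\tau)\to\vartheta(\tau)-1$ for every $\tau>0$ as $h\to0$.*

*Proof.* Let $N_i=\|f\|_{H^k(U_i)}$. The Bramble–Hilbert lemma provides a polynomial $p$ of degree less than $k$ with
$$
\|f-p\|_{L^\infty(U_i)}\le CR^{k-1}N_i,\qquad\|\partial^\beta(f-p)\|_{L^2(U_i)}\le CR^{k-|\beta|}N_i\quad(|\beta|\le k).
$$
Since $\int f\,d\eta_i=\int(f-p)\,d\eta_i$, every index satisfies
$$
\Big|\int f\,d\eta_i\Big|\le CR^{k+1}N_i=Cr^kh^kRN_i .
$$
For interior $i$, apply (4.7) to $\psi=\chi_i(f-p)$ and use (4.8). This gives
$$
\Big|\int f\,d\eta_i\Big|\le Ch^kRN_i+C(\sqrt h+r^{-k})R^{k+1}N_i\le Ch^kRN_i .
$$
Summing with the Cauchy–Schwarz inequality, we obtain the bound
$$
Ch^k\big(1+r^k(r\sqrt h)^{1/2}\big)\|f\|_{H^k}\le Ch^k\|f\|_{H^k}.
$$

For the second claim, let $x\in\mathcal G$ have distance at least $R$ from the edges of the triangles. By (4.1), (4.2), and (4.5),
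$$
H_\tau\nu(x)\to\sum_{n\in\mathbb Z}\int_{\mathbb R}G_\tau(y,n)\,dy=\vartheta(\tau),
$$
uniformly in such $x$. The remaining points carry $\nu$-mass $O(r\sqrt h)$, and $H_\tau\nu\le C_\tau$ everywhere. $\square$

### 4.3. Simple curves

*Proof of Proposition 4.1.* The measure $\nu/h$ has mass $L$. Its density with respect to arclength on $\mathcal G$ is $W=(1+r^{-1/2})w$, and $1<W<2$ for small $h$.

By Lemma A.1, $\nu/h$ is a weak limit of arclength measures of simple, smooth curves of length $L$. These curves satisfy (1), by (4.5). The embedding $H^k(\mathcal M)\subseteq C(\mathcal M)$ is compact, so the convergence also holds in $H^{-k}$.

Choose $\gamma_L$ so that $h$ times its arclength measure is within $h^{k+1}$ of $\nu$ in $H^{-k}$. Then (2) follows from Lemma 4.2. For fixed $\tau$, the quantities $D_{\gamma_L}(\tau)^{1/2}$ and $D_\nu(\tau)^{1/2}$ differ by $O(h)$. This gives (3). $\square$

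## 5. Local limits and proofs of the main theorems

### 5.1. Local limits

Let $\gamma_L$ be a curve of length $L$. Choose a point $x$ and an orthonormal frame at $x$ uniformly at random. Let $\sigma_L$ be $1/h$ times the arclength measure of $\gamma_L$, written in the chart $y\mapsto\exp_x(hy)$ on $|y|<\operatorname{inj}(\mathcal M)/h$. This is the random measure in Theorem 1.3.

**Proposition 5.1.** *Suppose that $L^se_s(\gamma_L)$ is bounded along a sequence $L\to\infty$. Then a subsequence of $\sigma_L$ converges in distribution to a random measure $\sigma$ that satisfies the assumptions of Theorem 2.2. Its law is rotation invariant. Along this subsequence,*
$$
\liminf D_{\gamma_L}(\tau)\ge\mathbb E\,\big(G_{\tau/2}*\sigma(0)\big)^2-1,\qquad\tau>0.\tag{5.1}
$$

*Proof.* By the definition of $D_{\gamma_L}$,
$$
\mathbb E\Big(\int h^2H_{\tau/2}(x,\exp_xhy)\,d\sigma_L(y)\Big)^2\le1+D_{\gamma_L}(\tau).\tag{5.2}
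$$
The right-hand side is bounded, by (4.4). By (4.1), the moments $\mathbb E\,\sigma_L(B)^2$ are therefore bounded for every disc $B$. So the sequence is tight.

Pass to a convergent subsequence. By Skorokhod's theorem, we may assume that $\sigma_L\to\sigma$ vaguely almost surely. Fatou's lemma shows that $\sigma$ has finite second moments. Applied to (5.2), it also gives (5.1).

*Intensity.* Since $hL=A$, Fubini's theorem gives $\mathbb E\int\phi\,d\sigma_L\to\int\phi\,dy$ for $\phi\in C_c(\mathbb R^2)$. The bounded second moments give uniform integrability, so $\sigma$ has intensity one.

*Invariance.* Rotation invariance holds by construction. For $v\in\mathbb R^2$, move the frame by parallel transport along the geodesic from $x$ to $\exp_x(hv)$. This map preserves the uniform measure on the frame bundle. The corresponding change of magnified charts converges locally uniformly to a translation by $-v$. Hence $\sigma$ is stationary.

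*Curves.* Let $z\in\operatorname{supp}\sigma$, and choose $z_L\in\operatorname{supp}\sigma_L$ with $z_L\to z$. Parametrize the magnified curve by its magnified arclength, starting at $z_L$. Its period $L/h$ tends to infinity. So, for every bounded parameter interval and all large $L$, the image of Lebesgue measure on that interval is at most $\sigma_L$. The Lipschitz constants in the chart are $1+o(1)$ on such intervals. By the Arzelà–Ascoli theorem, a subsequence converges to a $1$-Lipschitz map $c$ with $c(0)=z$ and $c_*(dy)\le\sigma$. $\square$

### 5.2. Proofs of Theorems 1.2 and 1.3

*Proof of Theorem 1.2.* For the lower bound, consider a sequence along which $L^se_s(\gamma_L)$ has a finite limit. Proposition 5.1 and Theorem 2.2 give
$$
\liminf D_{\gamma_L}(\tau)\ge\vartheta(\tau)-1,\qquad\tau>0,
$$
along a subsequence. Fatou's lemma in (4.3) shows that the limit is at least $c_s$.

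For the upper bound, take the curves of Proposition 4.1. Property (1) and (4.2) give $D_{\gamma_L}(\tau)\le C\tau^{-1/2}$ for $\tau\le1$. Property (2) and (4.4) give $D_{\gamma_L}(\tau)\le C\tau^{-k}$. By property (3) and dominated convergence in (4.3),
$$
L^se_s(\gamma_L)\to c_s,\qquad\tfrac12<s<k .
$$

Finally, let $k=k(L)$ tend to infinity slowly enough that this convergence holds for every rational $s>1/2$. The functions $s\mapsto\log(L^se_s(\gamma_L))$ are convex, so the convergence extends to all $s>1/2$. $\square$

*Proof of Theorem 1.3.* Let $\sigma$ be any subsequential limit from Proposition 5.1. By (5.1), Fatou's lemma, and (4.3),
$$
\int_0^\infty\tau^{s-1}\Big(\mathbb E\,\big(G_{\tau/2}*\sigma(0)\big)^2-\vartheta(\tau)\Big)\,d\tau\le0 .
$$
By Theorem 2.2, the integrand is nonnegative. So it vanishes for some $\tau$, and $\sigma$ is almost surely a grating. Translation and rotation invariance determine the law of a random grating. Hence the whole family converges. $\square$

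### 5.3. From surfaces to the sphere

*Proof of Theorem 1.1.* The first formula is Theorem 1.2 with $A=4\pi$.

For the second, let $\mathcal P_l$ denote the Legendre polynomials. The classical expansion
$$
|x-z|=\frac43-\sum_{l\ge1}\frac{4\,\mathcal P_l(x\cdot z)}{(2l-1)(2l+3)}
$$
and the addition theorem give
$$
\frac43-\frac1{L^2}\int_\gamma\int_\gamma|x-z|=\sum_{j\ge1}\frac{4\,\hat\gamma_j^2}{(4\lambda_j^2-3)\sqrt{4\lambda_j^2+1}} .
$$
Since $\lambda_j^2\ge2$, the right-hand side lies between $\frac12e_{3/2}(\gamma)^2$ and $\frac12e_{3/2}(\gamma)^2+Ce_{5/2}(\gamma)^2$. Now apply Theorem 1.2, using its simultaneously optimal curves for the upper estimate, and note that $\frac12c_{3/2}^2=8\zeta(3)$. $\square$

## 6. Beyond curves: sets of prescribed perimeter

For sets, Lemma 2.5 is replaced by the standard translation estimate for functions of bounded variation. Its relation to the autocorrelation function is described in [16], and estimates of this type are used for stripe formation in [17].

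*Proof of Theorem 1.5.* Rescale so that $a=1$, and put $u=1_E-1_{\mathbb T\setminus E}$. With normalized Fourier coefficients on the dual lattice, we have $\hat u(0)=0$ and
$$
e_s(E)^2=\sum_{\xi\ne0}(2\pi|\xi|)^{-2s}|\hat u(\xi)|^2.
$$
Let $n_E$ be the unit normal on the reduced boundary $\partial^*E$. For every $y\in\mathbb R^d$,
$$
1-\int u(x)u(x+y)\,d\mu(x)=\int|u(x+y)-u(x)|\,d\mu(x)\le\frac2{|\mathbb T|}\int_{\partial^*E}|y\cdot n_E| .\tag{6.1}
$$

*The inequality.* For $\kappa>0$ and $|y|\le1$, define
$$
g_\kappa(y)=\frac{\sinh\big(\kappa(1-|y|)\big)}{4\kappa\cosh^2(\kappa/2)},\qquad g_0(y)=\frac{1-|y|}4,
$$
and extend these functions by zero to $\mathbb R$. The distribution $\kappa^2g_\kappa-g_\kappa''$ consists of point masses at $0$ and $\pm1$. Computing them gives, for $\kappa\ge0$,
$$
\hat g_\kappa(\xi)=\frac{1-\cos^2(\pi\xi)/\cosh^2(\kappa/2)}{\kappa^2+4\pi^2\xi^2}\ \le\ F_\kappa(\xi):=\frac1{\kappa^2+4\pi^2\xi^2}.
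$$
Equality holds for $\xi\in\mathbb Z+\frac12$.

Each $g_\kappa$ is decreasing on $[0,1]$, so Lemma 2.3 provides a positive measure $g_\kappa^\sharp$ on $\mathbb R^d$. Its projection onto the direction $n_E$ is $g_\kappa$, whatever that direction is. We integrate (6.1) against $g_\kappa^\sharp$ and use $\operatorname{Per}(E)=|\mathbb T|$. This gives
$$
\sum_{\xi\neq0}F_\kappa(|\xi|)|\hat u(\xi)|^2\ge\sum_\xi\hat g_\kappa(|\xi|)|\hat u(\xi)|^2\ge\int_{-1}^1(1-2|y|)\,g_\kappa(y)\,dy .\tag{6.2}
$$
On $[-1,1]$, we have the Fourier series
$$
1-2|y|=\sum_{\xi\in\mathbb Z+1/2}\frac{e^{2\pi i\xi y}}{\pi^2\xi^2}.
$$
Hence the last integral in (6.2) equals $\sum_{\xi\in\mathbb Z+1/2}F_\kappa(\xi)/(\pi\xi)^2$. This is the value of the left-hand side for a lamellar set of width one.

Taking $\kappa=0$ proves the inequality for $s=1$. For $0<s<1$, integrate (6.2) using
$$
(2\pi|\xi|)^{-2s}=\frac{2\sin\pi s}\pi\int_0^\infty\kappa^{1-2s}F_\kappa(|\xi|)\,d\kappa .
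$$

*The equality case.* Suppose that equality holds. The support of $g_\kappa^\sharp$ is the closed unit ball, and both sides of (6.1) are continuous in $y$. So (6.1) is an equality for $|y|\le1$.

Fix $\theta\in(0,1)$ and compare this equality for $y$, $\theta y$, and $(1-\theta)y$. For almost all $(x,y)$ with $|y|<1$, we find that
$$
u(x)=u(x+y)\quad\Longrightarrow\quad u(x+\theta y)=u(x).\tag{6.3}
$$

Lift $E$ to $\mathbb R^d$. Let $p,q$ be density points of $E$ with $|p-q|<1$, and let $z=p+\theta(q-p)$. Choose $p'$ and $z'$ independently and uniformly in the balls of radius $\varepsilon$ around $p$ and $z$. Put $q'=p'+(z'-p')/\theta$.

The law of $(p',q'-p')$ is absolutely continuous. The point $q'$ lies within $C_\theta\varepsilon$ of $q$ and has density at most $C_\theta\varepsilon^{-d}$. Therefore $p',q'\in E$ with probability tending to one as $\varepsilon\to0$. By (6.3), the same holds for $z'$. So $z$ is a density point of $E$. The same argument applies to the complement of $E$.

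In every open ball of diameter one, the density points of $E$ and of its complement thus form disjoint convex sets whose union has full measure. If both are nonempty, a hyperplane separates them. Consequently, the essential boundary of $E$ is a union of hyperplanes with mutual distances at least one. These hyperplanes are parallel. They form a periodic family, and $\operatorname{Per}(E)=|\mathbb T|$ forces every gap to equal one. $\square$

*Proof of Corollary 1.6.* We have $\int|\nabla v|^2=|\mathbb T|\,e_1(E)^2$. By Theorem 1.5,
$$
\frac{\mathcal E_\alpha(E)}{|\mathbb T|}\ge\frac1a+\frac{\alpha a^2}{12}\ge\frac3{2a_*}.
$$
Equality holds exactly for lamellar sets of width $a_*$.

For every nonzero vector $\xi$ of the dual lattice, the set $\{\sin2\pi\xi\cdot x>0\}$ is lamellar of width $1/(2|\xi|)$. As $\alpha\to\infty$, we can choose $\xi$ so that $2|\xi|a_*\to1$. $\square$

## Appendix A. From weighted graphs to simple curves

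**Lemma A.1.** *Let $\mathcal G$ be the graph of Section 4.1, and let $W$ be smooth with $1<W<2$. Then $W$ times the arclength measure of $\mathcal G$ is a weak limit of arclength measures of simple, smooth, closed curves of length $\int_{\mathcal G}W$. These curves can be chosen so that their length in every ball $B_\varrho$ is at most $C(\varrho+\operatorname{length}(\mathcal G\cap B_{2\varrho}))$, with $C$ independent of $h$.*

*Proof.* Remove small, disjoint discs around the vertices, and replace each multiple edge by nearby disjoint copies. An even number of edge ends lies on the boundary of each disc. Join them in pairs by disjoint chords. This produces disjoint, simple closed curves. Choose the pairings so that the number of curves is minimal.

Suppose that there are at least two curves. Since $\mathcal G$ is connected, some disc has two cyclically adjacent ends $p,q$ that belong to different curves. Let $p',q'$ be their partners. The chords $pp'$ and $qq'$ border a common region of the disc. So replacing them by $pq$ and $p'q'$ creates no crossing, and it merges the two curves. This contradicts minimality.

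We thus obtain one simple curve, and we round its corners. As the discs shrink and the copies approach their edges, its arclength measure converges weakly to that of $\mathcal G$.

Let $c$ be such a curve, parametrized by arclength on an interval, with unit normal $n$. Define a bounded, smooth function $\beta>0$ by
$$
\frac1{2\pi}\int_0^{2\pi}\sqrt{1+\beta(y)^2\cos^2\phi}\,d\phi=W(c(y)).
$$
Cut $\beta$ off smoothly in short neighborhoods of the endpoints of the interval. For small $\varepsilon$, the curve
$$
y\mapsto\exp_{c(y)}\big(\varepsilon\,\beta(y)\sin(y/\varepsilon)\,n(y)\big)
$$
is a normal graph over $c$. It is therefore simple, smooth, and closed. As $\varepsilon\to0$, its speed converges weakly to $W\circ c$ outside the cutoff regions.

The limiting length is continuous and strictly increasing under multiplication of $\beta$ by a positive constant. So a factor $1+o(1)$ makes the length exactly $\int_{\mathcal G}W$.

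Finally, the number of strands near each edge or vertex is bounded, and the normal graphs have bounded slope. This gives the estimate in balls. $\square$
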